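\documentclass[reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\pa}{\partial}\newcommand{\na}{\nabla}
\newcommand{\wh}{\widehat}\newcommand{\ls}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}\newcommand{\lin}{\mathrm{lin}}

\begin{document}
\title[Interactions admitting Landau damping in Sobolev spaces]{A Characterization of the Interaction Potentials Admitting Nonlinear Landau Damping in Sobolev Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov equation on $\T^d\times\R^d$ near a Penrose-stable equilibrium, with an interaction potential $W$ that is at most as singular as the Coulomb potential. We prove that nonlinear Landau damping holds in Sobolev spaces, with a bounded loss of derivatives, if and only if the Fourier support of $W$ has a bounded number of points on each ray from the origin. In that case we find the exact rate for every mode. For small data in $H^s$, with $s$ large, the $k$-th mode of the density decays like $t^{-s+r(k)}$, where $r(k)$ counts the modes of $W$ lying beyond $k$ on its ray. Thus the Coulomb potential restricted to primitive frequencies loses no derivative at all. In contrast, for a Gaussian potential no estimate $|E(t)|\ls t^{-q}$ with $q>1$ holds uniformly on any Sobolev ball.
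\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Free transport on a torus turns regularity in velocity into decay in time. If the initial distribution has $s$ derivatives, every nonzero Fourier mode of the density is $O(t^{-s})$. Landau damping is the persistence of such decay under a self-consistent force. In the nonlinear problem it is disturbed by plasma echoes, in which one density oscillation triggers a larger one at a later time. Whether finitely many derivatives can pay for all the echoes depends on how the particles interact.

We study this dependence for the Vlasov equation on $\T^d_x\times\R^d_v$, where $\T=\R/2\pi\Z$ and $d\geq1$:
\begin{equation}\label{V}
\pa_tf+v\cdot\na_xf+E\cdot\na_vf=0,\qquad \wh E(t,k)=-ik\,\wh W(k)\wh\rho(t,k),\qquad \rho=\int_{\R^d}f\,dv .
\end{equation}
The symbol $\wh W$ is real and even, and satisfies
\begin{equation}\label{W}
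|\wh W(k)|\leq C_W|k|^{-2}\qquad(k\neq0).
\end{equation}
We assume that its support $S=\{k\in\Z^d\setminus\{0\}:\wh W(k)\neq0\}$ is not empty. The equilibrium $\mu(v)\geq0$ is a Schwartz function of integral one which satisfies the Penrose condition
\begin{equation}\label{P}
\inf_{k\neq0}\ \inf_{\operatorname{Re}\lambda\geq0}\Big|1+\int_0^\infty e^{-\lambda t}K_k(t)\,dt\Big|>0,\qquad K_k(t)=\wh W(k)|k|^2t\,\wh\mu(kt).
\end{equation}
The Maxwellian satisfies \eqref{P} whenever $\wh W\geq0$. We ask for which $W$ small Sobolev perturbations of $\mu$ are damped with a bounded loss of derivatives, and how large the loss is.

\underline{Gevrey regularity and plasma echoes.}
The linear theory goes back to Landau \cite{Landau} and Penrose \cite{Penrose}. Mouhot and Villani \cite{MV} proved nonlinear damping for analytic and nearly analytic data under \eqref{W}. Their analysis of echoes predicts that $\wh W(k)\sim|k|^{-1-\gamma_0}$ requires Gevrey-$(2+\gamma_0)$ regularity. The predicted range was reached in \cite{BMM}; see also \cite{GNR} and, for the endpoint in the Coulomb case, \cite{IPWW}. In these results the required regularity is governed by the decay of $\wh W$.

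For the power laws $\wh W(k)=\pm|k|^{-1-\gamma_0}$ and certain small equilibria, Bedrossian \cite{B} constructed long nonlinear echo chains, which exclude a bounded loss in Sobolev spaces. He pointed out that this leaves open the possibility of damping at a slower rate. For the Coulomb potential, Zillinger \cite{Z} analyzed linear echo chains around travelling waves, and Luo \cite{Luo1} constructed a damped solution whose profile diverges in a high Sobolev norm. At low regularity, BGK waves give a different obstruction \cite{LZ}.

\underline{Damping in finite regularity.}
On the torus, the known positive result is due to Faou and Rousset \cite{FR}. They treat $d=1$ and the potential $\cos x$, and indicate the extension to trigonometric polynomials of degree $M$. Their bound on the force is $O(t^{2M-1-s})$ for data in a weighted $H^s$ space. As explained in \cite{Bsum}, a potential with finitely many modes supports only finitely many successive echoes. On $\R^3$, with screened interactions, dispersion plays a similar role \cite{BMM2}. To our knowledge, Sobolev damping on the torus has not been proved for any potential with infinitely many modes, nor disproved for any smooth potential.

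\underline{The present work.}
We settle the question for every potential satisfying \eqref{W}. The answer does not involve the decay of $\wh W$ or the size of its support. It depends only on the \emph{rank} $r(k)$ of a frequency $k\neq0$ and the \emph{ray multiplicity} $m$:
\begin{equation}\label{rm}
r(k)=\#\{\ell\in S:\ell=\lambda k\ \text{for some}\ \lambda>1\},\qquad m=\sup_{e\neq0}\#\big(S\cap\{\lambda e:\lambda>0\}\big).
\end{equation}
Damping with bounded loss holds exactly when $m<\infty$, and the loss is then $m-1$. For $d=1$ this shows that the class of potentials in \cite{FR} cannot be enlarged. For $d\geq2$ the admissible class contains singular potentials with infinitely many modes.

\subsection{Main results}
We write $g(t,z,v)=f(t,z+tv,v)-\mu(v)$ for the profile and $g_0=g(0)$. We use the weighted Sobolev norm
\[
\|h\|_s^2=\sum_{|\alpha|\leq\lfloor d/2\rfloor+1}\ \sum_{k\in\Z^d}\int_{\R^d}\jp{k,\xi}^{2s}|\pa_\xi^\alpha\wh h(k,\xi)|^2d\xi .
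\]
All data are real. We call $g_0$ \emph{admissible} if it is a Schwartz function with mean zero and $\mu+g_0\geq0$. Conditions \eqref{W} and \eqref{P} are assumed throughout.

\begin{thm}[Damping]\label{T1}
Let $m<\infty$ and $s\geq3m+4d+5$. There are $\eps_0,C>0$ with the following properties.
\begin{enumerate}
\item If $\eps=\|g_0\|_s\leq\eps_0$, the solution of \eqref{V} is global and
\begin{equation}\label{main}
|\wh\rho(t,k)|\leq C\eps\,\jp{k,kt}^{-s}\jp{t/|k|}^{r(k)}\qquad(t\geq0,\ k\neq0).
\end{equation}
Moreover $\|E(t)\|_{L^\infty}\leq C\eps\jp t^{m-1-s}$, and $\|g(t)-g_\infty\|_{s-m-d-2}\leq C\eps\jp t^{-2}$ for some $g_\infty$.
\item Let $s'=s+m+2d+4$. If $\|g_0\|_{s'},\|g_0'\|_{s'}\leq\eps_0$, then the difference of the two densities satisfies \eqref{main} with $\eps$ replaced by $\|g_0-g_0'\|_s$.
\end{enumerate}
\end{thm}

The next theorem shows that every exponent in \eqref{main} is attained. It does not assume $m<\infty$.

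\begin{thm}[Optimality]\label{T2}
Let $k\neq0$, and let $n$ be an integer with $0\leq n\leq r(k)$. There is $s_1$ such that for every $s\geq s_1$ and $\eps>0$ one can find $c_*>0$, times $t_i\to\infty$ and admissible data with $\|g_0^i\|_s\leq\eps$, whose solutions exist on $[0,t_i]$ and satisfy
\[
|\wh{\rho^i}(t_i,k)|\geq c_*\,t_i^{\,n-s}.
\]
\end{thm}

\begin{cor}[Characterization]\label{C1}
The following are equivalent. In \textup{(b)} and \textup{(c)} the estimate is required for all admissible data with $\|\cdot\|_s\leq\eps$, for as long as the solutions exist.
\begin{enumerate}[\upshape(a)]
\item $m<\infty$.
\item There is $\Lambda$ such that, for each sufficiently large $s$ and some $\eps,C>0$, one has $\|E(t)\|_{L^\infty}\leq C\jp t^{\Lambda-s}$.
\item For some $s,\eps,C>0$ one has $\|E(t)-E'(t)\|_{L^\infty}\leq C\|g_0-g_0'\|_s$ uniformly in $t$.
\end{enumerate}
When these conditions hold, the least possible $\Lambda$ is $m-1$.
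\end{cor}

If the points of $S$ on a ray are not too sparse, the loss is not only unbounded but total.

\begin{thm}[Total loss]\label{T3}
Suppose that for every $N$ some ray contains points $k_0,\dots,k_n\in S$, with $n\geq1$ and $|k_0|<\dots<|k_n|$, such that
\begin{equation}\label{long}
|k_n-k_0|\geq N\max_i|k_i-k_{i-1}|.
\end{equation}
Let $s\geq1$, $\eps>0$, $q>1$ and $\sigma_0>0$. Then there are $k\in S$, admissible data with $\|g_0^i\|_s\leq\eps$, and times $t_i,t_i'\to\infty$ in the intervals of existence of their solutions, such that
\[
t_i^q\,|\wh{E^i}(t_i,k)|\to\infty,\qquad\|g^i(t_i')\|_{\sigma_0}\to\infty .
\]
\end{thm}

\begin{rmk}
The symbol $\wh W(k)=|k|^{-2}\mathbf 1_{\gcd(k)=1}$ has $m=1$. For $d\geq2$ it keeps a proportion $1/\zeta(d)$ of the Coulomb modes, and yet its force decays at the free-transport rate $t^{-s}$. On the other hand, \eqref{long} holds whenever $\wh W$ has no zero on some lattice ray. So Theorem~\ref{T3} applies to $\wh W(k)=e^{-|k|^2}$, and also to the Coulomb potential, near every equilibrium satisfying \eqref{P}.
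\end{rmk}

\begin{rmk}
For a trigonometric polynomial of degree $M$ on $\T$, Theorem~\ref{T1} lowers the loss $2M-1$ of \cite{FR} to $m-1\leq M-1$, at the price of a larger minimal $s$. The weights displayed in the arXiv version of \cite[Section 5]{FR} give the lowest mode the fastest rate. Theorem~\ref{T2} shows that this ordering has to be reversed in general. This does not affect their bound on the force.
\end{rmk}

\begin{rmk}
As in \cite{B}, our negative results concern estimates that are uniform on a ball of data. We do not claim that the field of an individual solution fails to tend to zero. If $m=\infty$ but \eqref{long} fails, as for $S=\{\pm2^j\}$, then \textup{(b)} and \textup{(c)} are false, but we do not decide whether some fixed polynomial rate survives.
\end{rmk}

\subsection{Notations and conventions}
We set $\jp{k,\xi}=(1+|k|^2+|\xi|^2)^{1/2}$ and
\[
\wh h(k,\xi)=(2\pi)^{-d}\iint h\,e^{-ik\cdot z-i\xi\cdot v}dz\,dv,\qquad\wh\rho(k)=(2\pi)^{-d}\int\rho\,e^{-ik\cdot x}dx,\qquad\wh\mu(\xi)=\int\mu\,e^{-i\xi\cdot v}dv .
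\]
A \emph{weight} is a positive function $B\in C^1[1,\infty)$ with $0\leq\lambda B'(\lambda)\leq(s+1)B(\lambda)$. The norm $\|h\|_B$ is defined like $\|h\|_s$, with $B(\jp{k,\xi})$ in place of $\jp{k,\xi}^s$. Sobolev embedding on unit balls in $\xi$ gives the trace inequality
\begin{equation}\label{trace}
\sum_k\sup_\xi\big|B(\jp{k,\xi})\wh h(k,\xi)\big|^2\ls\|h\|_B^2,
\end{equation}
with a constant that is the same for all weights. We abbreviate $P=\jp{\ell,\ell t}\sim|\ell|\jp t$ for $\ell\neq0$. Norms in $\ell^1$ and $\ell^2$ are taken over the frequency $\ell\neq0$.

\subsection{Main idea of the proof}
\subsubsection{Coordinate shift}
Let $\pa_v^t=\na_v-t\na_z$ and $\cE=E(t,z+tv)$. Then $\pa_tg+\cE\cdot\pa_v^t(\mu+g)=0$. For $F=\mu+g$ this reads
\begin{equation}\label{F}
\pa_t\wh F(t,k,\xi)=-\sum_{\ell\in S}\wh W(\ell)\wh\rho(t,\ell)\,\ell\cdot(\xi-kt)\,\wh F(t,k-\ell,\xi-\ell t),\qquad\wh\rho(t,k)=\wh F(t,k,kt).
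\end{equation}

\subsubsection{Counting echoes along a ray}
The mode $\ell$ at time $\tau$ produces an echo in the mode $k$ at a later time $t$ when $kt\approx\ell\tau$. The echo gains a factor of order $\tau$. That such resonances require nearly collinear frequencies was observed in \cite{MV} and exploited in \cite{BMM2}. On the lattice, if $\ell$ is not a multiple $\lambda k$ with $\lambda\geq1$, then $|kt-\ell\tau|\geq\tau/|\ell|$. We therefore measure the loss in powers of $t/|k|$ rather than $t$. With this choice all interactions are harmless except those that move inward along a ray, and these are counted by $r(k)$.

We combine this with a bounded low norm and a growing top norm, as in \cite{BMM,FR}. Mode-dependent weights also appear in \cite{FR}. Such a scheme normally loses one more derivative, through the action of the early field on high frequencies. We recover it by restarting Duhamel's formula at a time that depends on the frequency.

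\subsubsection{Reduction to a ray}
For the lower bounds we fix a primitive vector $e\in\Z^d$ and take data that depend on $x$ only through $e\cdot x$. We put
\[
w_j=|e|^2\wh W(je),\qquad F_j(t,\eta)=\wh F(t,je,\eta e),\qquad\rho_j(t)=\wh\rho(t,je).
\]
Then $|jw_j|\ls1$, and \eqref{F} restricts to
\begin{equation}\label{ray}
\pa_tF_j(t,\eta)=-\sum_{\ell\neq0}\ell w_\ell\,\rho_\ell(t)\,(\eta-jt)\,F_{j-\ell}(t,\eta-\ell t),\qquad\rho_j(t)=F_j(t,jt).
\end{equation}
A \emph{chain} is a list of integers $1\leq j_0<\dots<j_n=J$, with $n\geq0$, such that $j_1,\dots,j_n$ are exactly the integers $j\in(j_0,J]$ with $w_j\neq0$. Its gaps are $p_i=j_i-j_{i-1}$. We write $G$ for the largest gap, and $G=1$ if $n=0$.

\subsubsection{Construction of the background and the seed}
As in \cite{B,DM}, we add a small high-frequency seed to a low-frequency background. Backgrounds that generate no field were used in \cite{Z}. From \cite{Luo2} we take the use of a profile with nonnegative, compactly supported Fourier transform, together with a homogeneous tail that keeps the distribution positive.

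Choose $\varphi$ with $\wh\varphi\in C_c^\infty(\R^d)$ such that $\psi(\eta)=\wh\varphi(\eta e)$ is nonnegative, is supported in $[1,2]$ and has integral one. Choose a positive Schwartz function $\varpi$ of integral one with $|\varphi|\ls\varpi$. For instance, mollify $\sup_{|u|\leq1}|\varphi(\cdot+u)|$, add a Gaussian and normalize. For small $\beta>0$ the function $\mu_\beta=(1-\beta)\mu+\beta\varpi$ still satisfies \eqref{P}. We take
\begin{equation}\label{data}
f_0=\mu_\beta+2\operatorname{Re}\Big[\Big(\chi\sum_{p=1}^Gb_p\,e^{-ipe\cdot x}+a\,e^{iJe\cdot x+iTe\cdot v}\Big)\varphi(v)\Big],\qquad b_p=c\min\{1,T^{\theta p-1}\}.
\end{equation}
Here $T$ is large, $c$ and $a$ are small, $\theta\in(0,1]$ and $\chi\in[\frac12,1]$. Let $F^{\rm in}_p$ denote the initial value of $F_p$. The three parts of \eqref{data} contribute to it as follows:
\begin{center}
\begin{tabular}{lll}
homogeneous part: & $\wh{\mu_\beta}(\eta e)$ & in the mode $0$,\\
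background: & $\chi b_p\,\psi(\pm\eta)$ & in the modes $\mp p$,\\
seed: & $a\,\psi(\pm\eta-T)$ & in the modes $\pm J$.
\end{tabular}
\end{center}
If $a=0$, the freely transported datum has constant density for $t\geq0$. It is then an exact solution with $E\equiv0$. The datum is admissible when $a,c\ll\beta$, and
\begin{equation}\label{size}
\|g_0\|_s\leq\beta\|\varpi-\mu\|_s+C_s(c+aT^s).
\end{equation}
Set
\[
X=aT^{\theta(J-j_0)},\qquad Y=a\prod_{i=1}^n(Tb_{p_i}).
\]
The quantity $Y$ is the size of the last echo along the chain, and $X$ will bound the whole density.

\begin{prop}\label{P1}
Fix $e$, a small $\beta$, and a chain. There are $M,c_0,C>0$ with the following property. Let $\theta\in(0,1]$ and $c\in(0,c_0]$, let $T$ be large enough in terms of $\theta$, and let $a>0$ satisfy $TX\leq c_0$. Put $t_+=(T+M)/j_0$. Then for some $\chi\in[\frac12,1]$ the datum \eqref{data} is admissible, its solution exists on $[0,t_+]$, and
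\begin{equation}\label{low1}
\sup_{T/j_0\leq t\leq t_+}|\rho_{j_0}(t)|\geq C^{-1}Y-CTX^2 .
\end{equation}
If $w_{j_0}\neq0$, then also
\begin{equation}\label{low2}
\sup_{T\leq\eta\leq T+M+2}\big|\wh g\big(t_+,(j_0-G)e,\eta e\big)\big|\geq Tb_G\big(C^{-1}Y-CTX^2\big)-CT^{-1}.
\end{equation}
\end{prop}

\subsubsection{Linear and nonlinear analysis}
For a general $W$ the echo coefficients have arbitrary signs, and many paths lead from $J$ to $j_0$. Positivity therefore cannot exclude cancellation. Instead we use that the linear response is a polynomial in $\chi$, whose top coefficient comes from a single path.

Nonlinear interactions create harmonics, which start echo chains of their own. The amplitudes $b_p$ are chosen so that a step of length $p$ gains at most $T^{\theta p}$. One exponential weight then controls all these chains at once, in an expansion of the solution in powers of the field.

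\subsection{Organization of the paper}
Section 2 bounds the profile in terms of the density, and Section 3 closes the density estimate. Section 4 treats the linear echo chain. Section 5 controls the nonlinear terms and proves Proposition~\ref{P1}. The main results are deduced in Section 6. Appendix A contains the resolvent estimate.

\section{Energy estimates for the profile}
In this section and the next, $m<\infty$ and $s\geq3m+4d+5$. We set
\[
\sigma=s-m-d-1,\qquad\gamma=m+2d+1 .
\]
We work with smooth solutions on a finite interval $[0,T_*]$, and no constant depends on $T_*$. Define
\[
[\rho]=\sup_{t\leq T_*}\ \sup_{k\neq0}\ \jp{k,kt}^s\jp{t/|k|}^{-r(k)}|\wh\rho(t,k)| .
\]
Since $r(\ell)\leq m-1$ for $\ell\in S$, the field of any density satisfies
\begin{equation}\label{E}
|\wh E(t,\ell)|\ls[\rho]\,|\ell|^{-1-s}\jp t^{m-1-s}.
\end{equation}

We treat both parts of Theorem~\ref{T1} together. Let $g,g'$ be two solutions, and let $\rho$, $E$ belong to $g$. Put $h=g-g'$, and let $\rho_h$, $E_h$ be the differences of the densities and of the fields. Then
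\begin{equation}\label{h}
\pa_th+\cE\cdot\pa_v^th+\cE_h\cdot\pa_v^t(\mu+g')=0 .
\end{equation}
We assume one of the following.
\begin{enumerate}[(I)]
\item $g'=0$, $[\rho]\leq1$, and $\|g(t)\|_{d+2}\leq1$ on $[0,T_*]$.
\item Both solutions satisfy the conclusions of Theorem~\ref{T1}(1) at the regularity $s'$, with $\eps\leq1$. In particular $\|g'(t)\|_{s+d+2}\ls1$.
\end{enumerate}

\begin{lem}[Weighted energy inequality]\label{L1}
For every weight $B$,
\begin{equation}\label{en}
\frac d{dt}\|h\|_B\ls\jp t^{-2}\|h\|_B+\jp t\,\|B(P)\wh{E_h}\|_{\ell^2}.
\end{equation}
\end{lem}
\begin{proof}
Multiply \eqref{h} by $v^\alpha$, apply $B(\jp\na)$, and pair with $B(\jp\na)(v^\alpha h)$. The vector field $\cE\cdot\pa_v^t$ is real and divergence free, so it contributes only through its commutators with $B(\jp\na)$ and $v^\alpha$. Write $(k,\xi)=(k',\xi')+(\ell,\ell t)$ and $D=\jp{k',\xi'}$. In Fourier variables these commutators are bounded by
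\[
\sum_\ell|\wh E(t,\ell)|\,Q\sum_{|\alpha'|\leq|\alpha|}|\pa_\xi^{\alpha'}\wh h(k',\xi')|,\qquad Q=\jp tD\,|B(\jp{k,\xi})-B(D)|+B(\jp{k,\xi}).
\]
We have $|\jp{k,\xi}-D|\leq P$. By the definition of a weight,
\[
Q\ls\jp tPB(D)\quad\text{if }P\leq D/2,\qquad Q\ls\jp tDB(P)\quad\text{if }P>D/2 .
\]
In both cases $Q\ls\jp tP^{s+1}B(D)$.

In case (I) we have $E=E_h$, and we use the first two bounds. By Young's inequality the $L^2$ norm of the commutators is at most a constant times
\begin{equation}\label{tame}
\jp t\|P\wh E\|_{\ell^1}\|h\|_B+\jp t\|B(P)\wh E\|_{\ell^2}\|h\|_{d+2}.
\end{equation}
Here $\jp t\|P\wh E\|_{\ell^1}\ls\jp t^{m+1-s}\leq\jp t^{-2}$ by \eqref{E}. In case (II) we use the third bound, which gives $\jp t\|P^{s+1}\wh E\|_{\ell^1}\|h\|_B$. By \eqref{E} at the regularity $s'$, this is $\ls\jp t^{-2}\|h\|_B$.

For the last term of \eqref{h} we use $B(\jp{k,\xi})\ls B(P)D^{s+1}$. Its norm is then at most a constant times $\jp t\|B(P)\wh{E_h}\|_{\ell^2}\|\mu+g'\|_{s+d+2}$.
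\end{proof}

We apply the lemma with three weights. The third one records that the growth of the top norm has not yet reached very high frequencies.

\begin{prop}[Bounds for the profile]\label{P2}
Let $y=\|h(0)\|_s+[\rho_h]$. For $t\leq T_*$,
\begin{equation}\label{prof}
\|h(t)\|_\sigma\ls y,\qquad\|h(t)\|_s\ls y\jp t^\gamma .
\end{equation}
Moreover, for every $(k,\xi)$, with $\Xi=\jp{k,\xi}$,
\begin{equation}\label{high}
\Xi^s|\wh h(t,k,\xi)|\ls\|h(0)\|_s+y\,\Xi^{-1}\big((1+t)^{\gamma+3}-1\big).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{E}, $\jp t\|P^\sigma\wh{E_h}\|_{\ell^2}\ls y\jp t^{-d-1}$. Gronwall's inequality in \eqref{en} gives the first bound.

For the second, use \eqref{E} when $|\ell|\leq\jp t^3$. When $|\ell|>\jp t^3$, use \eqref{trace} and $|\wh{E_h}|\ls|\ell|^{-1}|\wh{\rho_h}|$. This gives
\[
\|P^s\wh{E_h}\|_{\ell^2}\ls y\jp t^{m-1+3d/2}+\jp t^{-3}\|h\|_s .
\]
Hence $\frac d{dt}\|h\|_s\ls\jp t^{-2}\|h\|_s+y\jp t^{\gamma-1}$, which proves \eqref{prof}.

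Finally take the weight $B(\lambda)=\lambda^{s+1}/(\Xi+\lambda)$. Then $B(P)|\wh{E_h}|\ls\Xi^{-1}\jp tP^s|\wh{\rho_h}|$. By \eqref{trace} and \eqref{prof}, the last term of \eqref{en} is $\ls y\,\Xi^{-1}(1+t)^{\gamma+2}$. Integrate in time, and use $\|h(0)\|_B\leq\|h(0)\|_s$, $B(\Xi)=\Xi^s/2$ and \eqref{trace}. This proves \eqref{high}.
\end{proof}

\section{Estimates of the density}
This section closes the estimate for $[\rho_h]$. We first bound the echo kernel, then the bilinear terms, and then invert the Volterra equation. The following lemma is the only place where the geometry of $S$ enters.

\begin{lem}[Echo kernel]\label{L2}
Let $k\neq0$, $\ell\in S$, $0\leq\tau\leq t$ and $D=\jp{k-\ell,kt-\ell\tau}$. Then
\[
\frac{|k|(t-\tau)}{|\ell|}\jp{\tau/|\ell|}^{r(\ell)}\ls D^{m+1}\jp{t/|k|}^{r(k)} .
\]
\end{lem}
\begin{proof}
If $\ell=k$, then $|k|(t-\tau)\leq D$ and the claim follows. In general
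\[
|k|(t-\tau)\leq|kt-\ell\tau|+|k-\ell|\tau\leq D(1+\tau),
\]
so the left-hand side is $\ls D\jp{\tau/|\ell|}^{r(\ell)+1}$. If $\ell=\lambda k$ with $\lambda>1$, then $r(\ell)+1\leq r(k)$ and $\tau/|\ell|\leq t/|k|$, which suffices.

In the remaining cases we show $\tau/|\ell|\leq D$. This suffices because $r(\ell)+1\leq m$. If $\ell=\lambda k$ with $\lambda<1$, then $kt-\ell\tau=(t-\tau)k+(1-\lambda)\tau k$ has length at least $|k-\ell|\tau\geq\tau$. If $k$ and $\ell$ are not parallel, then $|k|^2|\ell|^2-(k\cdot\ell)^2$ is a positive integer. The distance from $k$ to the line $\R\ell$ is therefore at least $1/|\ell|$, and $|kt-\ell\tau|\geq t/|\ell|\geq\tau/|\ell|$.
\end{proof}

For a density $\rho_1$, a profile $h_2$ and $0\leq t_*\leq t$, define
\[
\mathcal B(\rho_1,h_2)=\int_{t_*}^t\sum_{\ell\in S}\wh W(\ell)\,\ell\cdot k\,(t-\tau)\,\wh{\rho_1}(\tau,\ell)\,\wh{h_2}(\tau,k-\ell,kt-\ell\tau)\,d\tau .
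\]
From now on $\Xi=\jp{k,kt}$.

\begin{prop}[Bilinear estimate]\label{P3}
Suppose that $\|h_2(\tau)\|_\sigma\leq y_2$ and $\|h_2(\tau)\|_s\leq y_2\jp\tau^\gamma$ on $[0,T_*]$. Then
\[
\Xi^s|\mathcal B(\rho_1,h_2)|\ls[\rho_1]\,y_2\Big(\jp{t/|k|}^{r(k)}+\Xi(1+t_*)^{-\gamma-3}\Big).
\]
\end{prop}
\begin{proof}
With $D$ as in Lemma~\ref{L2} we have $\Xi\leq D+\jp{\ell,\ell\tau}$. We split according to which term is larger.

\underline{Case 1: $D\leq\jp{\ell,\ell\tau}$.} Here $|\wh{\rho_1}(\tau,\ell)|\ls[\rho_1]\Xi^{-s}\jp{\tau/|\ell|}^{r(\ell)}$ and $|\wh{h_2}|\ls y_2D^{-\sigma}$. By \eqref{W} and Lemma~\ref{L2}, this region contributes to $\Xi^s|\mathcal B|$ at most a constant times
\[
[\rho_1]\,y_2\jp{t/|k|}^{r(k)}\sum_{\ell\neq0}\int_\R D^{m+1-\sigma}d\tau .
\]
Since $\sigma-m-1\geq d+3$, the integrand is at most $\jp{k-\ell}^{-d-1}\jp{kt-\ell\tau}^{-2}$. The sum is therefore bounded.

\underline{Case 2: $D>\jp{\ell,\ell\tau}$.} Here $|\wh{h_2}|\ls y_2\jp\tau^\gamma\Xi^{-s}$ and $|k|(t-\tau)\leq\Xi$. By \eqref{E}, this region contributes at most a constant times
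\[
[\rho_1]\,y_2\,\Xi\int_{t_*}^\infty(1+\tau)^{\gamma+m-1-s}d\tau\ls[\rho_1]\,y_2\,\Xi(1+t_*)^{-\gamma-3},
\]
because $s\geq2\gamma+m+3$.
\end{proof}

We now choose $t_*$ so as to balance Case 2 against \eqref{high}.

\begin{prop}[Density estimate]\label{P4}
There is $C_1$ such that, for every $\kappa\in(0,1)$,
\begin{equation}\label{close}
[\rho_h]\leq C_1\Big(\|h(0)\|_s+\kappa y+\kappa^{-1}\big([\rho]+\sup_{t\leq T_*}\|g'(t)\|_s\big)y\Big).
\end{equation}
\end{prop}
\begin{proof}
Put $H(t,k)=\wh{\rho_h}(t,k)+\int_0^tK_k(t-\tau)\wh{\rho_h}(\tau,k)d\tau$. Integrate the Fourier transform of \eqref{h} from $t_*$ to $t$ at $\xi=kt$. This gives
\begin{equation}\label{H}
H(t,k)=\wh h(t_*,k,kt)+\int_0^{t_*}K_k(t-\tau)\wh{\rho_h}(\tau,k)d\tau-\mathcal B(\rho,h)-\mathcal B(\rho_h,g').
\end{equation}
Define $t_\Xi$ by $(1+t_\Xi)^{\gamma+3}=1+\kappa\Xi$, and take $t_*=\min\{t,t_\Xi\}$. By \eqref{high}, the first term of \eqref{H} is $\ls\Xi^{-s}(\|h(0)\|_s+\kappa y)$.

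For the second term, let $\tau\leq t_*$ and $u=t-\tau$. Then
\[
|K_k(u)|\ls|k|^{-1}\jp{ku}^{-s-1},\qquad\Xi^{s+1}\ls\jp{k,k\tau}^s\,|k|(1+t_*)\,\jp{ku}^{s+1}.
\]
Since $r(k)\leq m$, the second term is $\ls y\,\Xi^{-s-1}t_*(1+t_*)^{m+1}$. This is at most $\kappa y\,\Xi^{-s}$, because $t_*(1+t_*)^{m+1}\leq(1+t_*)^{\gamma+3}-1\leq\kappa\Xi$.

The last two terms vanish if $t_*=t$. Otherwise $\Xi(1+t_*)^{-\gamma-3}\leq\kappa^{-1}$, and Propositions~\ref{P2} and \ref{P3} apply. Thus $[H]$ is bounded by the right-hand side of \eqref{close}.

Finally, $\wh{\rho_h}=H+R_k*H$ by Lemma~\ref{LA}. For $\tau\leq t$ we have $\jp{k,kt}\ls\jp{k,k\tau}\jp{k(t-\tau)}$ and $\jp{\tau/|k|}\leq\jp{t/|k|}$. The same lemma therefore gives $[\rho_h]\ls[H]$.
\end{proof}

\section{Linear analysis of the echo chain}
We turn to the lower bounds, in the setting of Proposition~\ref{P1}. In this section and the next, constants may depend on $W$, $e$, $\mu_\beta$, the chain and $M$. They do not depend on $T$, $\theta$, $c$, $a$ or $\chi$.

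Linearize \eqref{ray} around the solution with $a=0$, and let $\rho^\lin$ be the resulting density. Take $j\geq1$. A background mode $p\neq0$ couples $\rho^\lin_{j-p}(\tau)$ to $\rho^\lin_j(t)$, and its profile is evaluated at the frequency $j(t-\tau)+p\tau$. For $p>0$ this frequency is nonnegative, while the profile is supported in $[-2,-1]$. So only the modes $p<0$ act. In the variables $u_j(\eta)=\rho_j^\lin(\eta/j)$ the linearized equation becomes
\begin{equation}\label{lin}
u_j+\mathsf K_j*u_j=a\,\mathbf 1_{j=J}\,\psi(\eta-T)-\chi\sum_{p=1}^Gb_pw_{j+p}\int\Big(\eta-\frac{j\eta'}{j+p}\Big)\psi(\eta-\eta')\,u_{j+p}(\eta')\,d\eta',
\end{equation}
where $\mathsf K_j(\eta)=w_j\,\eta\,\wh{\mu_\beta}(\eta e)\mathbf 1_{\eta>0}$.

We set $u_j=0$ for $j>J$ and solve \eqref{lin} successively for $j=J,J-1,\dots,1$. The negative modes of $\rho^\lin$ are the complex conjugates of the positive ones. Each $u_j$ is supported in $[T+1,\infty)$. Hence, for large $T$,
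\begin{equation}\label{van}
\rho_j^\lin=0\ \text{ on }[0,T/J]\ \text{ for all }j,\qquad\rho_j^\lin=0\ \text{ on }[0,t_+]\ \text{ for }0<|j|<j_0 .
\end{equation}

\begin{prop}[Size of the last echo]\label{P5}
There is $M>0$, depending only on $W$, $e$, $\mu_\beta$ and the chain, such that for large $T$
\[
\max_{1/2\leq\chi\leq1}|I(\chi)|\gtrsim Y,\qquad I(\chi)=\int_T^{T+M}u_{j_0}(\eta)\,d\eta .
\]
\end{prop}
\begin{proof}
Let $\mathsf R_j$ be the resolvent of $\mathsf K_j$, which is integrable by Lemma~\ref{LA} applied to $\mu_\beta$. Put
\[
\Psi=\psi^{*(n+1)}*(\delta_0+\mathsf R_{j_0})*\dots*(\delta_0+\mathsf R_{j_n}).
\]
This function is integrable and supported in $[0,\infty)$. Moreover $\int\Psi=\prod_i(1+\int\mathsf K_{j_i})^{-1}\neq0$. We fix $M$ so that $\int_0^M\Psi\neq0$.

By \eqref{lin}, $u_{j_0}$ is a sum over decreasing paths from $J$ to $j_0$, with one factor $\chi$ for each step. A step can start only from a mode $j$ with $w_j\neq0$, that is, from one of $j_1,\dots,j_n$. Thus $I$ is a polynomial of degree at most $n$, and only the path $j_n\to\dots\to j_0$ contributes to the coefficient of $\chi^n$.

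On $[T,T+M]$ the function $u_{j_0}$ depends only on the values of the other $u_j$ on the same interval. For $\eta,\eta'$ in this interval,
\[
\eta-\frac{j_{i-1}\eta'}{j_i}=\frac{p_i}{j_i}\,T+O(1).
\]
The coefficient of $\chi^n$ is therefore
\[
(-1)^n\,Y\prod_{i=1}^n\frac{p_iw_{j_i}}{j_i}\,\Big(\int_0^M\Psi+O(T^{-1})\Big).
\]
All norms on the space of polynomials of degree at most $n$ are equivalent, and the claim follows.
\end{proof}

\section{Estimates of the expansion in powers of the field}
This section compares the nonlinear density with $\rho^\lin$. We prescribe a density, expand the solution of the resulting transport equation, and solve for the self-consistent density by contraction.

Put $t_-=T/J$ and $L=\theta\log T$. We take $T$ so large that $1\leq L\leq t_-/2$. For $t\in[t_-,t_+]$ define
\[
\lambda(t)=L\Big(\frac1t-\frac1{t_+}\Big),\qquad A_j(t)=\exp\big(|j|+\lambda(t)|j|t\big),\qquad\|\rho\|_*=\sum_{j\neq0}\int_{t_-}^{t_+}A_j(t)|\rho_j(t)|\,dt .
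\]
The weight $A_j(t)$ is nonincreasing in $t$ and at least $e^{|j|}$. We consider densities with $\rho_{-j}=\overline{\rho_j}$ that vanish for $t<t_-$ and have $T\|\rho\|_*$ small.

\subsection{The expansion}
The field of such a density is integrable in time with values in smooth functions. Let $f$ solve the linear transport equation with this field and the datum \eqref{data}. Then $F_j$ satisfies the evolution equation in \eqref{ray}, and $|F_j|\leq1$ by conservation of mass. Iterating Duhamel's formula gives
\begin{equation}\label{dyson}
F_j(t,\eta)=\sum_{N\geq0}(-1)^N\sum_{\ell_1,\dots,\ell_N}\int_{t_-<\tau_N<\dots<\tau_1<t}\ \prod_{i=1}^N\big(\ell_iw_{\ell_i}\rho_{\ell_i}(\tau_i)\,\Theta_i\big)\,F_p^{\rm in}(\zeta)\,d\tau .
\end{equation}
Here $p=j-\sum_i\ell_i$, $\zeta=\eta-\sum_i\ell_i\tau_i$, and
\begin{equation}\label{theta}
\Theta_i=\eta-j\tau_i-\sum_{i'<i}\ell_{i'}(\tau_{i'}-\tau_i)=\zeta-p\tau_i-\sum_{i'>i}\ell_{i'}(\tau_i-\tau_{i'}).
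\end{equation}
To justify \eqref{dyson}, use the first expression for $\Theta_i$ and the inequality $x^N\leq N!\,e^x$:
\begin{equation}\label{crude}
\prod_{i=1}^N|\Theta_i|\leq N!\,t_+^N\,e^{|\eta|/t_++|j|}\prod_{i=1}^Ne^{|\ell_i|}.
\end{equation}
The ordering of the times supplies a factor $1/N!$. Hence the $N$-th term and the $N$-th remainder are both at most $e^{|\eta|/t_++|j|}(CT\|\rho\|_*)^N$, and the series converges to $F_j$.

\subsection{Bounds for the density}
Set $\eta=jt$ in \eqref{dyson}, with $j\neq0$. Denote by $\mathcal H_N$, $\mathcal P_N$ and $\mathcal S_N$ the $N$-th terms coming from the homogeneous part, the background and the seed. We have $\mathcal H_0=\mathcal P_0=0$. The term $\mathcal S_0$ vanishes for $t<t_-$.

\begin{lem}[Multilinear bounds]\label{L3}
For $N\geq1$,
\[
\|\mathcal H_N\|_*\leq T^{-1}(CT\|\rho\|_*)^N,\qquad\|\mathcal P_N\|_*\leq c\,T^{-1}(CT\|\rho\|_*)^N,\qquad\|\mathcal S_N\|_*\leq X(CT\|\rho\|_*)^N,
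\]
and $\|\mathcal S_0\|_*\leq CX$.
\end{lem}
\begin{proof}
We first transfer the weight from the output to the inputs. The decay of the weight in time then absorbs the factors $\Theta_i$.

\underline{Step 1: Transfer of the weight.} Let $Z=\sum_i|\ell_i|(t-\tau_i)$. Since $\zeta-pt=\sum_i\ell_i(t-\tau_i)$, the second expression in \eqref{theta} gives
\begin{equation}\label{Z}
|\zeta-pt|\leq Z,\qquad|\Theta_i|\leq|\zeta|+|p|t_++Z .
\end{equation}
We have $|j|\leq|p|+\sum|\ell_i|$, $|j|t\leq|\zeta|+\sum|\ell_i|\tau_i$ and $(\lambda(\tau)-\lambda(t))\tau=L(t-\tau)/t$. Therefore
\begin{equation}\label{W1}
A_j(t)\leq\exp\big(|p|+\lambda(t)|\zeta|-LZ/t\big)\prod_iA_{\ell_i}(\tau_i).
\end{equation}
If $p=0$, then $|j|\leq\sum|\ell_i|$. Since $\lambda(t)t=L(1-t/t_+)$, in this case also
\begin{equation}\label{W2}
A_j(t)\leq e^{-LZ/t_+}\prod_iA_{\ell_i}(\tau_i).
\end{equation}

\underline{Step 2: The three parts of the datum.} For the background, $1\leq|p|\leq G$ and $|\zeta|\leq2$. Then $\lambda(t)|\zeta|\leq1$ and $Z\geq|p|t-2$. The exponential in \eqref{W1} is thus $\ls T^{-\theta|p|}e^{-Z/t_+}$. By \eqref{Z}, $\prod|\Theta_i|\ls N!\,t_+^Ne^{Z/t_+}$. Since $b_{|p|}\leq cT^{\theta|p|-1}$,
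\[
b_{|p|}\,A_j(t)\prod_i|\Theta_i|\ls c\,T^{-1}N!\,t_+^N\prod_iA_{\ell_i}(\tau_i).
\]

For the seed, $|p|=J$ and $|\zeta|\leq T+2$. Then $\lambda(t)|\zeta|\leq\lambda(t_-)(T+2)\leq L(J-j_0)+O(1)$. The same bound for $\prod|\Theta_i|$ holds, so
\[
a\,A_j(t)\prod_i|\Theta_i|\ls X\,N!\,t_+^N\prod_iA_{\ell_i}(\tau_i).
\]
This includes the case $N=0$.

For the homogeneous part, $p=0$. Then $|\Theta_i|\leq2Z$ by \eqref{Z}, and $\Theta_N=\zeta$. By \eqref{W2},
\[
A_j(t)\prod_i|\Theta_i|\leq|\zeta|\,(N-1)!\,(2t_+)^{N-1}\prod_iA_{\ell_i}(\tau_i).
\]

\underline{Step 3: Integration.} Fix $p$ and the pairs $(\ell_i,\tau_i)$, and integrate in $t$ first. We have $d\zeta=j\,dt$ with $|j|\geq1$. The functions $\psi(\zeta)$ and $\zeta\wh{\mu_\beta}(\zeta e)$ are integrable, so this integral is bounded. Only finitely many $p$ occur, and $|\ell w_\ell|\ls1$. The remaining sum and ordered integral of $\prod A_{\ell_i}(\tau_i)|\rho_{\ell_i}(\tau_i)|$ equal $\|\rho\|_*^N/N!$. Since $t_+\ls T$, the lemma follows.
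\end{proof}

\begin{prop}[The nonlinear density]\label{P6}
If $c$ and $TX$ are small enough, then \eqref{V} has a smooth solution on $[0,t_+]$ with the datum \eqref{data}. The nonzero modes of its density vanish for $t<t_-$, and
\begin{equation}\label{nl}
\|\rho\|_*+\|\rho^\lin\|_*\ls X,\qquad\|\rho-\rho^\lin\|_*\ls TX^2 .
\end{equation}
\end{prop}
\begin{proof}
The term $\mathcal H_1$ is minus the convolution with the kernel in \eqref{P} associated with $\mu_\beta$. Let $\mathcal R$ be convolution with the corresponding resolvent. It is bounded for $\|\cdot\|_*$ by Lemma~\ref{LA}, because $A_j$ is nonincreasing. The condition $\rho_j(t)=F_j(t,jt)$ becomes
\begin{equation}\label{fix}
\rho=(1+\mathcal R)\big(\mathcal S_0+\mathcal P_1(\rho)+\mathcal N(\rho)\big),\qquad\mathcal N=\sum_{N\geq2}(\mathcal H_N+\mathcal P_N)+\sum_{N\geq1}\mathcal S_N .
\end{equation}
By Lemma~\ref{L3}, the linear operator $\mathcal P_1$ has norm $O(c)$. On a ball $\|\rho\|_*\leq C'X$ we have $\|\mathcal N(\rho)\|_*\ls TX^2$. The Lipschitz constant of $\mathcal N$ on this ball is $O(TX)$. Indeed, each term is multilinear, and telescoping a difference in the proof of Lemma~\ref{L3} costs only a factor $N$.

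For $C'$ large, and then $c$ and $TX$ small, the right-hand side of \eqref{fix} is a contraction of this ball. It preserves the symmetry $\rho_{-j}=\overline{\rho_j}$. The fixed point is the density of the transport solution $f$ that it generates, so $f$ solves \eqref{V}. Since $f$ is continuous in time with values in Schwartz functions, it is a classical solution.

The density $\rho^\lin$ of Section 4 has finitely many modes, vanishes for $t<t_-$, and solves \eqref{fix} with $\mathcal N$ removed. The bounds \eqref{nl} follow by inverting $1-(1+\mathcal R)\mathcal P_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
Take $M$ and $\chi$ from Proposition~\ref{P5}. Take $c_0$ so small that Proposition~\ref{P6} applies and the datum is admissible; note that $a\leq X\leq c_0/T$.

\underline{Proof of \eqref{low1}.} By \eqref{nl},
\[
\int_{T/j_0}^{t_+}\rho_{j_0}(t)\,dt=\frac{I(\chi)}{j_0}+O(TX^2).
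\]
The interval has length $M/j_0$, which gives \eqref{low1}.

\underline{Proof of \eqref{low2}.} We use \eqref{dyson} with $t=t_+$, $j=j_0-G$ and $T\leq\eta\leq T+M+2$. The factor $e^{|\eta|/t_++|j|}$ in \eqref{crude} is then bounded. The terms are estimated as follows.
\begin{itemize}
\item The term $N=0$, and the difference between $\wh F$ and $\wh g$, are $O(T^{-1})$, because $\wh\mu$ and $\wh{\mu_\beta}$ decay rapidly.
\item The homogeneous terms with $N\geq1$ have $\Theta_N=\zeta$, so their sum is $O(X)=O(T^{-1})$.
\item The seed terms with $N\geq1$ sum to $O(aTX)=O(T^{-1})$.
\item The background terms with $N\geq2$ sum to $O(b_GT^2X^2)$, because $b_p\leq b_G$.
\item In the background term with $N=1$, replacing $\rho$ by $\rho^\lin$ costs $O(b_GT^2X^2)$.
\end{itemize}
In the term that remains, $\ell_1\leq j+G=j_0$. Modes $\ell_1<0$ give $\zeta\geq T$, which is outside the support of the background. Modes $0<\ell_1<j_0$ vanish by \eqref{van}. So only $\ell_1=j_0$ contributes, and the term equals
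\[
-\chi b_Gw_{j_0}\int_T^{T+M}\Big(\eta-\frac{j\eta'}{j_0}\Big)\psi(\eta-\eta')\,u_{j_0}(\eta')\,d\eta' .
\]
Its integral over $\eta\in[T,T+M+2]$ is $-\chi b_Gw_{j_0}\big(GTI(\chi)/j_0+O(X)\big)$. Since $|I(\chi)|\gtrsim Y$, this proves \eqref{low2}.
\end{proof}

\section{Proof of the damping and instability results}
We first close the bootstrap of Sections 2 and 3. The lower bounds then follow from Proposition~\ref{P1} with two different choices of $\theta$.

\begin{proof}[Proof of Theorem~\ref{T1}]
By \eqref{tame} and \eqref{trace}, a smooth solution satisfies
\[
\frac d{dt}\|g\|_{s_*}\ls_{s_*}\jp t\,(1+\|g\|_{d+2})\,\|g\|_{s_*}\qquad\text{for every }s_*\geq d+2 .
\]
The usual energy method thus gives a unique local solution, which continues and stays smooth while $\|g\|_{d+2}$ is bounded. By approximation it suffices to treat smooth data. Fix $\kappa=1/(4C_1)$ in \eqref{close}, where we may assume $C_1\geq1$.

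\underline{Proof of (1).} Suppose that $[\rho]\leq\kappa/(4C_1)$ and $\|g\|_{d+2}\leq1$ on $[0,T_*]$. This holds for small $T_*$ if $\eps$ is small. We are in case (I), with $y=\eps+[\rho]$. Then \eqref{close} gives $[\rho]\leq C_1\eps+y/2$, so $[\rho]\leq(2C_1+1)\eps$. By \eqref{prof}, $\|g\|_{d+2}\leq\|g\|_\sigma\ls\eps$. For small $\eps$ both hypotheses are strictly improved, so they hold for all time.

This proves \eqref{main}, and the bound on $E$ follows from \eqref{E}. Finally, by Young's inequality and \eqref{E},
\[
\|\pa_tg\|_{\sigma-1}\ls\jp t\,\|P^{\sigma-1}\wh E\|_{\ell^1}\,(1+\|g\|_\sigma)\ls\eps\jp t^{-d-2}.
\]
Integration in time gives the limit $g_\infty$ and the stated rate.

\underline{Proof of (2).} Apply (1) at the regularity $s'$, decreasing $\eps_0$ if necessary. We are in case (II), and $[\rho]+\sup_t\|g'\|_s\ls\eps_0$. The quantity $[\rho_h]$ is finite on $[0,T_*]$ by \eqref{trace}. For small $\eps_0$, \eqref{close} gives $[\rho_h]\leq C_1\|h(0)\|_s+y/2$. Hence $[\rho_h]\ls\|h(0)\|_s$, uniformly in $T_*$.
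\end{proof}

In the remaining proofs we first choose $\beta$, and then $c$, so small that the right-hand side of \eqref{size} is at most $\eps$ whenever $aT^s\leq c$. Constants may now depend on $c$, and we let $T\to\infty$.

\begin{proof}[Proof of Theorem~\ref{T2}]
Write $k=j_0e$ with $e$ primitive and $j_0\geq1$. Complete the chain with the first $n$ points of $S$ beyond $k$ on its ray. Put $s_1=2(J-j_0)+2$, $\theta=1$ and $a=cT^{-s}$. Then $b_p=c$, and
\[
X=cT^{J-j_0-s},\qquad Y=c^{n+1}T^{n-s}.
\]
For $s\geq s_1$ we have $TX\to0$ and $TX^2=o(Y)$. By \eqref{low1}, $|\wh\rho(t,k)|\gtrsim T^{n-s}$ at some time $t=T/j_0+O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By Theorem~\ref{T1} and \eqref{E}, (a) implies (b) with $\Lambda=m-1$, and also (c).

For every integer $n$ with $0\leq n<m$ there is $k\in S$ with $r(k)\geq n$. Since $\|E\|_{L^\infty}\geq|k||\wh W(k)||\wh\rho(k)|$, Theorem~\ref{T2} shows that (b) forces $\Lambda\geq n$. So (b) implies (a), and $\Lambda\geq m-1$.

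Suppose finally that $m=\infty$, and let $s,\eps>0$ be given. Take $k=j_0e\in S$ and a chain with $n>s$. Apply Proposition~\ref{P1} with $\theta=1$ and $a=cT^{-s-2(J-j_0)-2}$. Again $TX\to0$ and $TX^2=o(Y)$, so $\sup_t\|E(t)\|_{L^\infty}\gtrsim aT^n$. The datum with the same background and no seed has $E'\equiv0$, and $\|g_0-g_0'\|_s\ls aT^s$. Since $n>s$, (c) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Fix $\delta\in(0,\frac12)$ with $1+\delta<q$ and $2\delta<\sigma_0$. Apply \eqref{long} with $N\geq2s$, and add all the intermediate points of $S$ on that ray. This gives a chain with $w_{j_0}\neq0$ and $J-j_0\geq2sG$. Put
\[
\theta=\frac{1-\delta}G,\qquad a=T^{-1-\delta-\theta(J-j_0)} .
\]
Then $\theta(J-j_0)\geq s$, so $aT^s\to0$. Also $b_p=cT^{\theta p-1}$ for all $p\leq G$. Therefore
\[
X=T^{-1-\delta},\qquad Y=c^nX,\qquad TX^2=T^{-\delta}X=o(Y),\qquad b_G=cT^{-\delta}.
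\]
By \eqref{low1}, $|\wh E(t,j_0e)|\gtrsim T^{-1-\delta}$ at some time $t\sim T$, so $t^q|\wh E(t,j_0e)|\to\infty$. By \eqref{low2}, a Fourier coefficient of $g(t_+)$ at a frequency of size $T$ has modulus $\gtrsim T^{-2\delta}$. By \eqref{trace}, $\|g(t_+)\|_{\sigma_0}\gtrsim T^{\sigma_0-2\delta}\to\infty$.
\end{proof}

\appendix
\section{The Volterra resolvent}
We include the following standard consequence of the Penrose condition; compare \cite{MV,FR,GNR}. All convolutions are taken on $[0,\infty)$.

\begin{lem}\label{LA}
Let $\mu$ be a Schwartz function satisfying \eqref{P}. The solution of $u+K_k*u=H$ is $u=H+R_k*H$, where
\[
\sup_{k\neq0}\int_0^\infty\jp{kt}^N|R_k(t)|\,dt<\infty\quad\text{for every }N,\qquad1+\int_0^\infty R_k=\Big(1+\int_0^\infty K_k\Big)^{-1}.
\]
Condition \eqref{P} persists under perturbations of $\mu$ that are small in the Schwartz topology.
\end{lem}
\begin{proof}
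In the variable $\eta=|k|t$ the kernel is $\wh W(k)\,\eta\,\wh\mu(\eta k/|k|)$. This function vanishes at $\eta=0$. It decays rapidly, together with all its derivatives, uniformly in $k$. Let $\Phi_k$ be its Laplace transform. Two integrations by parts give $|\Phi_k^{(i)}(\lambda)|\leq C_i\jp\lambda^{-2}$ on $\operatorname{Re}\lambda\geq0$, for every $i$.

By \eqref{P}, the function $-\Phi_k/(1+\Phi_k)$ is holomorphic in the right half-plane and satisfies the same bounds. Its inverse Laplace transform therefore vanishes for $\eta<0$ and is $O(\jp\eta^{-N-2})$, uniformly in $k$. Undoing the change of variable gives $R_k$, and evaluation at $\lambda=0$ gives the identity.

Finally, changing $\mu$ by $\mu_1$ changes $\Phi_k$ by at most $C_W\sup_{|\omega|=1}\int_0^\infty\eta\,|\wh{\mu_1}(\eta\omega)|\,d\eta$. This proves the last assertion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} J. Bedrossian, \emph{Nonlinear echoes and Landau damping with insufficient regularity}, Tunis. J. Math. 3 (2021), 121--205.
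\bibitem{Bsum} J. Bedrossian, \emph{A brief summary of nonlinear echoes and Landau damping}, Journ. \'Equ. D\'eriv. Partielles (2017), Exp. II.
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, Ann. PDE 2 (2016), Art. 4.
\bibitem{BMM2} J. Bedrossian, N. Masmoudi and C. Mouhot, \emph{Landau damping in finite regularity for unconfined systems with screened interactions}, Comm. Pure Appl. Math. 71 (2018), 537--576.
\bibitem{DM} Y. Deng and N. Masmoudi, \emph{Long-time instability of the Couette flow in low Gevrey spaces}, Comm. Pure Appl. Math. 76 (2023), 2804--2887.
\bibitem{FR} E. Faou and F. Rousset, \emph{Landau damping in Sobolev spaces for the Vlasov-HMF model}, Arch. Ration. Mech. Anal. 219 (2016), 887--902; arXiv:1403.1668.
\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, Math. Res. Lett. 28 (2021), 1679--1702.
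\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{Nonlinear Landau damping and wave operators in sharp Gevrey spaces}, arXiv:2405.04473.
\bibitem{Landau} L. Landau, \emph{On the vibrations of the electronic plasma}, J. Phys. USSR 10 (1946), 25--34.
\bibitem{LZ} Z. Lin and C. Zeng, \emph{Small BGK waves and nonlinear Landau damping}, Comm. Math. Phys. 306 (2011), 291--331.
\bibitem{Luo1} Y. Luo, \emph{Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold}, arXiv:2611.25540.
\bibitem{Luo2} Y. Luo, \emph{Eventual collisional relaxation after large echo-driven amplification in a weakly collisional Vlasov-Poisson-Fokker-Planck system}, arXiv:2611.16761.
\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.
\bibitem{Penrose} O. Penrose, \emph{Electrostatic instabilities of a uniform non-Maxwellian plasma}, Phys. Fluids 3 (1960), 258--265.
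\bibitem{Z} C. Zillinger, \emph{On echo chains in Landau damping: traveling wave-like solutions and Gevrey 3 as a linear stability threshold}, Ann. PDE 7 (2021), Art. 1.
\end{thebibliography}
\end{document}
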